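\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{thm}{Theorem}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{obs}[thm]{Observation}
\newtheorem{rem}[thm]{Remark}
\DeclareMathOperator{\hd}{hd}
\DeclareMathOperator{\reg}{reg}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathrm{e}}
\newcommand{\sm}{\setminus}
\newcommand{\step}[2]{\medskip\noindent\textbf{Step #1.} #2\smallskip}

\title{The number of Hamilton decompositions of dense regular digraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Ferber, Long and Sudakov showed that an $r$-regular oriented graph on $n$ vertices, with $r=cn$ and $c>3/8$, has $n^{(1-o(1))rn}$ decompositions into Hamilton cycles. They conjectured that the true number is $((1+o(1))r/\E^2)^{rn}$. We prove a stronger statement: for every fixed $c>0$, an $r$-regular digraph with $r\ge cn$ has either no Hamilton decomposition or $((1+o(1))r/\E^2)^{rn}$ of them. For oriented graphs with $c>1/4$ we determine which alternative holds. In particular, every large $r$-regular oriented graph with $r\ge n/3$ has a Hamilton decomposition, apart from three explicit graphs with $r=n/3$. The proof does not use the regularity lemma, and it gives a new proof of Kelly's conjecture for large tournaments.
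\end{abstract}

\section{Introduction}

A \emph{Hamilton cycle} of a digraph is a directed cycle containing all of its vertices, and a \emph{Hamilton decomposition} is a partition of the edge set into Hamilton cycles. A digraph with such a decomposition is \emph{$r$-regular} for some $r$, meaning that all indegrees and outdegrees equal $r$. Regularity alone is not sufficient, and the question of when it becomes so has received particular attention for \emph{oriented graphs}, the digraphs with no cycle of length two.

Kelly conjectured that every regular tournament has a Hamilton decomposition. K\"uhn and Osthus \cite{KO} proved this for large tournaments. They showed that every large regular robust outexpander of linear degree has a Hamilton decomposition, and deduced the same for $r$-regular oriented graphs on $n$ vertices with $r\ge cn$, for any fixed $c>3/8$.

It is then natural to ask for the number $\hd(G)$ of Hamilton decompositions of $G$. As observed in \cite{FLS}, applying Br\'egman's theorem to one cycle at a time shows that every $r$-regular digraph on $n$ vertices satisfies
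\begin{equation}\label{eq:upper}
\hd(G)\le\prod_{j=1}^r(j!)^{n/j}\le\Big(\frac r{\E^2}\Big)^{rn}\E^{O(n\log^2n)}.
\end{equation}
Ferber, Long and Sudakov \cite{FLS} proved that $\hd(G)=n^{(1-o(1))rn}$ for oriented graphs with $r=cn$ and $c>3/8$. Glebov, Luria and Sudakov \cite{GLS} had obtained an estimate of the same precision for undirected graphs. The lower bound of \cite{FLS} leaves a gap of $n^{o(n^2)}$ to \eqref{eq:upper}, and its authors conjectured that in fact $\hd(G)=((1+o(1))r/\E^2)^{rn}$.

Our first result proves this conjecture. It holds at every positive density, and its only other hypothesis is that there is a decomposition to count.

\begin{thm}\label{thm:count}
For every $c>0$ there is $\xi>0$ such that the following holds for sufficiently large $n$. If $G$ is an $r$-regular digraph on $n$ vertices with $r\ge cn$, then
\[
\hd(G)=0\qquad\text{or}\qquad \hd(G)=\Big((1\pm n^{-\xi})\frac r{\E^2}\Big)^{rn}.
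\]
\end{thm}

This leaves the question of which alternative holds. The constant $3/8$ is the semidegree threshold for Hamiltonicity of general oriented graphs, but regular ones behave differently. Lo, Patel and Y{\i}ld{\i}z \cite{LPY1,LPY2} proved Jackson's conjecture that they are Hamiltonian once $n\le4r+1$, for large $n$. For decompositions there is an obstruction at $r=n/3$. Let $\vec C_3(r)$ be the blow-up of a directed triangle with classes of size $r$. Granet \cite{Gra} noticed that reversing one triangle of $\vec C_3(r)$ gives a regular tripartite tournament with no Hamilton decomposition. Di Braccio, Lada, Patel, Pehova and Skokan \cite{DLPPS} proved that regular tripartite tournaments have approximate decompositions, conjectured that Granet's example is the only large one with no exact decomposition, and discussed the problem of lowering the constant $3/8$.

Granet's example is an instance of the following configuration. A directed triangle of $G$, with edges $e_1,e_2,e_3$ in some order, is \emph{locked} if there are two partitions
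\[
V(G)=X_1\cup X_2\cup X_3=Y_1\cup Y_2\cup Y_3
\]
such that $e_i$ goes from $X_i$ to $Y_{i+1}$ (indices modulo $3$), while every other edge goes from $X_i$ to $Y_i$ for some $i$. Our second result says that above density $1/4$ there is no other obstruction.

\begin{thm}\label{thm:exist}
Let $c>1/4$ be fixed, let $n$ be sufficiently large, and let $G$ be an $r$-regular oriented graph on $n$ vertices with $r\ge cn$. The following are equivalent.
\begin{enumerate}[(i)]
\item $G$ has a Hamilton decomposition (and hence $((1+o(1))r/\E^2)^{rn}$ of them).
\item Every edge of $G$ lies in a Hamilton cycle.
\item $G$ has no locked triangle.
\end{enumerate}
\end{thm}

The constant $1/4$ is best possible: the disjoint union of two regular tournaments of equal order has $n=4r+2$ and satisfies (iii) but not (i). Theorem \ref{thm:exist} also gives the exact degree that forces a decomposition. Fix a triangle $T$ in $\vec C_3(r)$. Let $\mathcal T_1(r)$, $\mathcal T_2(r)$ and $\mathcal T_3(r)$ be obtained by reversing, respectively, the edges of $T$, the edges with exactly one end in $T$, and both of these sets.

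\begin{cor}\label{cor:third}
Let $G$ be as in Theorem \ref{thm:exist}. Then $G$ contains $r-1$ edge-disjoint Hamilton cycles. If $r\ge n/3$, then $G$ has a Hamilton decomposition if and only if it is not isomorphic to $\mathcal T_1(r)$, $\mathcal T_2(r)$ or $\mathcal T_3(r)$.
\end{cor}

Thus \cite[Conjecture 5.1]{DLPPS} is false as stated, and becomes true once two more exceptions are added.

The main new ingredient is an absorber, built from small switches, which turns an arbitrary perfect matching into part of a family of Hamilton cycles. It is efficient enough to be used with degree $n^{1-\Omega(1)}$. This is what makes the sharp count possible, as anticipated in the concluding remarks of \cite{FLS}. Several other ideas come from earlier work. The plan of combining an absorber with an approximate decomposition is that of \cite{KO}, and counting by permanents follows \cite{FKS,GLS,FLS}. Splitting the bipartite double cover into expanders, and contracting matchings to find Hamilton cycles, are ideas from \cite{LPY1,LPY2}, which build on \cite{KLOS}. Balanced linear forests are used to handle exceptional edges in \cite{Gra,DLPPS}.

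\medskip
\noindent\textbf{Notation:} Digraphs have no loops or parallel edges, and their paths and cycles are directed. Throughout, $G$ has vertex set $V$ and $n=|V|$ is sufficiently large. Implicit constants depend only on $c$, and $a\pm b$ is a number in $[a-b,a+b]$.

The \emph{double cover} $B=B(G)$ is the bipartite graph on two copies $V^+,V^-$ of $V$ with an edge $u^+v^-$ for each edge $uv$ of $G$. We identify the edges of $G$ and $B$, and subgraphs with their edge sets. Degrees are measured in $B$, and $1$-factors of $G$ are perfect matchings of $B$. For $W\subseteq V$ we put $W^\pm=W^+\cup W^-$. For an edge set $L$, we write $V(L)\subseteq V$ for the set of ends of its edges, and say that $L$ \emph{covers} $z\in V^\pm$ if $z$ is an end of one of them in the double cover. A subset of $V^\pm$ is \emph{balanced} if it has equally many elements in $V^+$ and $V^-$. A function is \emph{balanced} if it has equal sums over $V^+$ and $V^-$. A \emph{linear forest} is a union of vertex-disjoint paths.

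\section{Tools}

This section contains the results we quote and some simple facts about expanders.

\subsection{Concentration inequalities}

We use the inequalities of Chernoff and McDiarmid in the following forms (see \cite{JLR}). If $X$ is hypergeometric or a sum of independent indicators, and $\mathbb EX\le\lambda$, then
\[
\mathbb P(|X-\mathbb EX|\ge a\lambda)\le2\E^{-a^2\lambda/3}\qquad(0<a\le1).
\]
If $X$ is a function of $N$ independent variables, each of which affects it by at most $C$, then $\mathbb P(|X-\mathbb EX|\ge t)\le2\E^{-2t^2/(NC^2)}$.

\subsection{Matchings and factors}

K\"onig's theorem states that a regular bipartite multigraph decomposes into perfect matchings. We also use the standard consequence of total unimodularity that weights in $[0,1]$ on the edges of a bipartite graph can be rounded to $0$ or $1$ so that the total at each vertex becomes its floor or its ceiling.

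By the theorem of Egorychev and Falikman \cite{Ego,Fal}, a $d$-regular digraph on $m$ vertices has at least $(d/\E)^m$ $1$-factors. Christoph, Dragani\'c, Gir\~ao, Hurley, Michel and M\"uyesser \cite[Theorem 1.1]{CDGHMM} proved that a uniformly random one has $O((m\log d)/d)$ cycles in expectation. Markov's inequality gives the following.

\begin{lem}\label{lem:factors}
If $m\le n$ and $d\ge n^{2/3}$, then every $d$-regular digraph on $m$ vertices has at least $\frac12(d/\E)^m$ $1$-factors with at most $\sqrt n$ cycles.
\end{lem}

\subsection{Bipartite expanders}

In the rest of this section, graphs are bipartite with classes contained in $V^+$ and $V^-$, and $n^{-1/100}\le\alpha\le1/\log n$. A graph $H$ is an \emph{$h$-expander} if $e(S,V(H)\sm S)\ge h|S|$ whenever $|S|\le|V(H)|/2$. In particular, its minimum degree is at least $h$.

\begin{lem}\label{lem:flow}
Let $H$ be an $h$-expander and $0<\rho<1$. Let $f:V(H)\to\mathbb Z$ be balanced, with $|f(v)-\rho\deg(v)|\le\min\{\rho,1-\rho\}h$ for all $v$. Then $H$ has a spanning subgraph with degree function $f$.
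\end{lem}

\begin{proof}
Let $b=f-\rho\deg$ on $V^+$ and $b=\rho\deg-f$ on $V^-$. Then $b$ sums to zero, so $|\sum_{v\in S}b(v)|\le\min\{\rho,1-\rho\}\,e(S,V(H)\sm S)$ for all $S$. By the max-flow min-cut theorem there is a flow with net outflow $b(v)$ at each $v$ which carries at most $\min\{\rho,1-\rho\}$ along each edge. Let $\phi(e)$ be its signed value on $e$ in the direction from $V^+$ to $V^-$. The weights $\rho+\phi(e)$ lie in $[0,1]$ and total $f(v)$ at each $v$. Now round them.
\end{proof}

\begin{lem}\label{lem:robust}
\begin{enumerate}[(i)]
\item Let $H$ be an $\alpha n$-expander. Suppose that $H'$ has minimum degree at least $\alpha n/2$, that $|V(H)\triangle V(H')|\le\alpha^3n$ and that $|E(H)\sm E(H')|\le\alpha^3n^2$. Then $H'$ is an $(\alpha n/4)$-expander.
\item Keep each edge of an $h$-expander independently with probability $\pi$, where $\pi h\ge\log^2n$. With probability $1-o(1)$ the result is a $(\pi h/2)$-expander in which each vertex $v$ has degree $\pi\deg(v)\pm n^{2/3}$, and at most $2\pi n$.
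\end{enumerate}
\end{lem}

\begin{proof}
In (i), the minimum degree deals with sets of size at most $\alpha n/4$. A larger set $S$ with $|S|\le|V(H')|/2$ is left by at least $\alpha n(|S|-\alpha^3n)-\alpha^3n^2\ge\alpha n|S|/4$ edges of $H'$. Part (ii) follows from Chernoff's inequality and a union bound, as there are at most $(2n)^k$ sets of size $k$.
\end{proof}

Expansion also passes to random vertex subsets. The proof is a container-type argument; see DeBiasio \cite{DeB} for a related result on robust expanders.

\begin{lem}\label{lem:sample}
Let $H$ be an $\alpha n$-expander and $p\ge n^{-1/100}$. Let $U\subseteq V(H)$ be a random set containing each vertex with probability $p$. Suppose that $V(H)$ can be partitioned into sets of size at most two whose intersections with $U$ are mutually independent. Then with probability $1-O(n^{-2})$, the graph $H[U]$ is a $p\alpha^5n$-expander and every $v\in V(H)$ has $p\deg(v)\pm n^{2/3}$ neighbours in $U$.
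\end{lem}

\begin{proof}
Let $\mathcal F$ consist of the sets $\{v\in V(H):\deg(v,T_1)>\deg(v,T_2)\}$ with $|T_1|,|T_2|\le3\sqrt n$. Then $|\mathcal F|\le\exp(O(\sqrt n\log n))$. By McDiarmid's inequality, with the stated probability the degrees are as claimed, $|U|=p|V(H)|\pm n^{2/3}\le 3pn$, and every $S'\in\mathcal F$ satisfies
\begin{equation}\label{eq:sample}
|S'\cap U|=p|S'|\pm n^{4/5},\qquad e(S'\cap U,U\sm S')\ge p^2e(S',V(H)\sm S')-n^{9/5}.
\end{equation}
Fix such a $U$, and let $S\subseteq U$ with $|S|\le|U|/2$. If $|S|\le p\alpha n/4$, then $S$ expands because $H[U]$ has minimum degree at least $0.9p\alpha n$. Otherwise it suffices to show that $e(S,U\sm S)\ge\alpha^4p^2n^2$, so suppose not.

Sampling $U$ with probability $n^{-1/2}$ gives a set $T$ of size at most $3\sqrt n$ such that $\deg(v,T\cap A)=n^{-1/2}\deg(v,A)\pm n^{1/3}$ for all $v$ and both $A\in\{S,U\sm S\}$. Let $S'\in\mathcal F$ be defined by $T_1=T\cap S$ and $T_2=T\sm S$. A vertex of $U$ with fewer than $p\alpha n/4$ neighbours across the cut $(S,U\sm S)$ lies in $S'$ if and only if it lies in $S$. Hence $|S\triangle(S'\cap U)|\le8\alpha^3pn$. It follows that $e(S'\cap U,U\sm S')\le25\alpha^3p^2n^2$, and that both $S'\cap U$ and $U\sm S'$ have at least $p\alpha n/5$ vertices. By \eqref{eq:sample}, both $S'$ and $V(H)\sm S'$ have at least $\alpha n/6$ vertices. Then \eqref{eq:sample} gives $e(S'\cap U,U\sm S')\ge\alpha^2p^2n^2/7$, a contradiction.
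\end{proof}

\subsection{Hamilton cycles in expanders}

A digraph on $m$ vertices is a \emph{robust $(\nu,\tau)$-outexpander} if, for every vertex set $S$ with $\tau m\le|S|\le(1-\tau)m$, at least $|S|+\nu m$ vertices have at least $\nu m$ inneighbours in $S$. The next result of Lo and Patel \cite[Theorem 1.3]{LP} is a quantitative form of a theorem of K\"uhn, Osthus and Treglown \cite{KOT}. Its proof avoids the regularity lemma.

\begin{thm}\label{thm:LP}
Suppose that $4(\log^2m/m)^{1/13}<\nu\le\tau\le\beta/16<1/16$. Then every robust $(\nu,\tau)$-outexpander on $m$ vertices with all indegrees and outdegrees at least $\beta m$ has a Hamilton cycle.
\end{thm}

Call $H$ \emph{$\alpha$-good} if it is an $\alpha n$-expander, $V(H)$ is balanced, and any two degrees differ by at most $\alpha^3n$.

\begin{lem}\label{lem:ham}
Let $H$ be $\alpha$-good with classes $X,Y$, and let $\sigma:Y\to X$ be a bijection. Then $H$ has a perfect matching $M:X\to Y$ such that $\sigma\circ M$ permutes $X$ in a single cycle.
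\end{lem}

\begin{proof}
Let $m=|X|\ge\alpha n$. Form a digraph on $X$ with an edge from $x$ to $\sigma(y)$ whenever $xy\in E(H)$ and $\sigma(y)\ne x$. We apply Theorem \ref{thm:LP} to it with $\nu=\alpha^3$, $\tau=\alpha/32$ and $\beta=\alpha/2$. Only robust outexpansion needs checking.

Let $S\subseteq X$ with $\tau m\le|S|\le(1-\tau)m$, and let $T=\{y\in Y:\deg(y,S)\ge2\nu m\}$. Suppose that $|T|<|S|+\nu m$. Then $e(S,Y\sm T)\le2\nu m^2$ and
\[
e(X\sm S,T)=\sum_{y\in T}\deg(y)-\sum_{x\in S}\deg(x)+e(S,Y\sm T)\le4\nu mn.
\]
So at most $6\nu mn<\alpha\tau mn$ edges leave $S\cup T$. This contradicts expansion, since $S\cup T$ and its complement both have at least $\tau m$ vertices.
\end{proof}

\section{Partitions of regular digraphs}

Here we split the double cover into expanders, and describe the linear forests that can be completed to Hamilton cycles inside them.

\subsection{Frames}

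\begin{dfn}
A \emph{$(\gamma,\eps)$-frame} of an $r$-regular digraph $G$ consists of a set $W\subseteq V$ with $|W|\le\eps n$ and a partition of $(V\sm W)^\pm$ into nonempty balanced sets $Z_1,\dots,Z_q$ such that
\begin{enumerate}
\item each $B_a:=B[Z_a]$ is a $\gamma n$-expander of minimum degree at least $r-\eps n$;
\item each $V_{ab}:=\{v:v^-\in Z_a,\ v^+\in Z_b\}$ is empty or has at least $\gamma n$ vertices.
\end{enumerate}
A pair $uv$ is \emph{internal} if $u^+$ and $v^-$ lie in the same $Z_a$. The edges of $G$ that are not internal are \emph{special}.
\end{dfn}

Note that $q\le n/(r-\eps n)$, that each vertex of $Z_a$ is on at most $\eps n$ special edges, and that there are at most $2\eps n^2$ special edges in all.

\begin{lem}\label{lem:frame}
For every $c>0$ there is $\xi>0$ such that every $r$-regular digraph with $r\ge cn$ has a $(2\gamma,\eps^3)$-frame, where $n^{-10^{-6}}\le\gamma\le n^{-2\xi}$ and $\eps=\gamma^{10^4}$. Moreover, $Z_a=Z_a^*\sm W^\pm$ for a partition $V^\pm=Z_1^*\cup\dots\cup Z_q^*$ in which every vertex has at least $r/q$ neighbours in its own part.
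\end{lem}

\begin{proof}
Set $q_0=\lceil2/c\rceil$, $\kappa=c/(2q_0)$, $\ell=q_0^2+1$ and $\delta_j=n^{-10^{-6(j+2)}}$, so that $\delta_j=\delta_{j+1}^{10^6}$. Call a partition of $V^\pm$ into $q\le q_0+1$ parts \emph{admissible} if each part has at least $\kappa n$ vertices and at most $\delta_{q\ell}n^2$ edges join different parts. The trivial partition is admissible. In an admissible partition, all but $o(n)$ vertices have $r-o(n)$ neighbours in their own part. So each part has at least $r-o(n)$ vertices on each side, and $q\le q_0$.

Choose an admissible partition $Z_1^*,\dots,Z_q^*$ with $q$ maximum and, subject to this, with the fewest edges between parts. Moving one vertex cannot reduce this number, so each vertex has at least $r/q\ge2\kappa n$ neighbours in its own part. Let $S\subseteq Z_a^*$ with $|S|\le|Z_a^*|/2$. If $|S|<\kappa n$ then $e(S,Z_a^*\sm S)\ge\kappa n|S|$. Otherwise $e(S,Z_a^*\sm S)>(\delta_{(q+1)\ell}-\delta_{q\ell})n^2$, by the maximality of $q$. Thus $B[Z_a^*]$ is a $(\delta_{(q+1)\ell}n/2)$-expander.

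Let $V_{ab}^*=\{v:v^-\in Z_a^*,\ v^+\in Z_b^*\}$. As $q^2<\ell$, there is $j$ with $q\ell\le j<(q+1)\ell$ such that no $|V^*_{ab}|$ lies in $(\delta_jn,\delta_{j+1}n]$. Put into $W$ all sets $V_{ab}^*$ of size at most $\delta_jn$, and all vertices having a copy with more than $\sqrt{\delta_j}\,n$ neighbours outside its part. These are $O(\sqrt{\delta_j}\,n)$ vertices.

Regard each remaining vertex of $V_{ab}^*$ as an arc from $a$ to $b$ in a multidigraph on $[q]$. Since $G$ is regular, the two sides of $Z_a^*$ differ in size by $O(\delta_jn)$. So the indegree and outdegree of each node differ by $O(\sqrt{\delta_j}\,n)$. Repeatedly move into $W$ the arcs of a path from a node with excess outdegree to one with excess indegree. When this stops, every $Z_a=Z_a^*\sm W^\pm$ is balanced and $|W|=O(\sqrt{\delta_j}\,n)$.

Take $\gamma=\delta_{j+1}^2$. Then $\sqrt{\delta_j}=o(\eps^3)$, and Lemma \ref{lem:robust}(i) shows that we have a $(2\gamma,\eps^3)$-frame. As $j$ is bounded in terms of $c$, a suitable $\xi$ exists.
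\end{proof}

Until the end of Section \ref{sec:count} we work under the following assumption.
\begin{quote}
$(*)$\quad $G$ is $r$-regular with $r\ge cn$ and has a fixed $(\gamma,\eps)$-frame, where $n^{-10^{-6}}\le\gamma\le\log^{-2}n$ and $\eps=\gamma^{10^4}$.
\end{quote}
In particular $q=O(1)$ and $\eps\ge n^{-1/100}$.

\subsection{Completing one Hamilton cycle}

Let $L$ be a linear forest on $V$, not necessarily contained in $G$, which covers $W^\pm$. We regard vertices outside $V(L)$ as paths of length zero. Define a multidigraph $\Gamma(L)$ on $[q]$ as follows: a maximal path from $u$ to $v$, with $u^-\in Z_a$ and $v^+\in Z_b$, gives an arc from $a$ to $b$.

\begin{dfn}
Such a forest $L$ is a \emph{seed} if $\Gamma(L)$ is weakly connected and the uncovered vertices of each $Z_a$ form a balanced set. A seed is \emph{small} if it consists of at most $\eps n$ special edges. A \emph{seed decomposition} is a partition of the special edges into $r$ small seeds, which may be empty.
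\end{dfn}

\begin{obs}\label{obs:seed}
Let $L$ be a seed and let $F$ be a linear forest of internal pairs with $V(F)\cap V(L)=\emptyset$. If each nonempty $V_{ab}$ has a vertex outside $V(L\cup F)$, then $L\cup F$ is a seed.
\end{obs}

Indeed, internal pairs preserve balance, and every arc of $\Gamma(L)$ has a parallel arc in $\Gamma(L\cup F)$.

\begin{lem}\label{lem:extend}
Let $L$ be a seed and $\eps\le\alpha\le\gamma$. For each $a$, let $H_a\subseteq B_a$ be an $\alpha$-good graph whose vertex set is the set of uncovered vertices of $Z_a$. Then $L$ can be extended to a Hamilton cycle using edges of $\bigcup_aH_a$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:ham} each $H_a$ has a perfect matching $M_a$, and $L\cup\bigcup_aM_a$ is a $1$-factor. For $a=1,\dots,q$ in turn, delete $M_a$. The cycles that used it break into paths, which define a bijection from $V(H_a)\cap V^-$ to $V(H_a)\cap V^+$. By Lemma \ref{lem:ham} we can replace $M_a$ by a matching that joins these paths into one cycle.

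Each step only merges vertex sets of cycles. So at the end, all vertices with a copy in $H_a$ lie on one cycle $C_a$. Every cycle is some $C_a$, because $L$ has no cycle. An arc of $\Gamma(L)$ from $a$ to $b$ shows that $C_a=C_b$, so there is only one cycle.
\end{proof}

\subsection{Short connecting paths}

\begin{lem}\label{lem:connect}
Let $J\subseteq G$ have maximum degree at most $\gamma^5n$, and let $F\subseteq V$ with $|F|\le\gamma^5n$. If $u\ne v$ and $u^-,v^+\in Z_a$, then there is a path from $u$ to $v$, of length between $2$ and $\gamma^{-3}$, which consists of internal edges outside $J$ and has no interior vertex in $F$.
\end{lem}

\begin{proof}
Join $b,b'\in[q]$ when $V_{bb'}\ne\emptyset$, and let $I$ be the component containing $a$. Let $V'$ be the set of vertices whose copies lie in $\bigcup_{b\in I}Z_b$. Then $u,v\in V'$, and no internal edge has exactly one end in $V'$.

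Suppose that $S\subseteq V'$ and $|S|,|V'\sm S|\ge r/2$. We claim that some $Z_b$ contains at least $\gamma n/2$ vertices of each of $S^\pm$ and $(V'\sm S)^\pm$. If not, then each $Z_b$ with $b\in I$ contains fewer than $\gamma n/2$ vertices of one of these two sets. It is the same set for $b$ and $b'$ whenever $V_{bb'}\neq\emptyset$, because then $|V_{bb'}|\ge\gamma n$. So it is the same set throughout $I$, and this set has fewer than $q\gamma n<r/2$ elements, a contradiction.

By the claim and the expansion of $B_b$, at least $\gamma^2n^2/2$ internal edges run between $S$ and $V'\sm S$. The numbers in the two directions differ by at most $\eps n^2$, so at least $\gamma^2n^2/5$ of them leave $S$.

Let $S_i$ be the set of vertices reachable from $u$ in between $1$ and $i$ steps along internal edges outside $J$, without entering $F\cup\{u,v\}$. Then $|S_1|\ge r/2$, and $|S_{i+1}|\ge|S_i|+\gamma^2n/6$ as long as $|V'\sm S_i|\ge r/2$. Hence $|V'\sm S_i|<r/2$ for some $i\le6\gamma^{-2}+1$. This $S_i$ sends an internal edge outside $J$ to $v$.
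\end{proof}

\section{Absorbers}

The aim of this section is to build a sparse subgraph which, together with any perfect matching of $B_a$, decomposes into Hamilton cycles. We first do this for matchings on a small prescribed set.

\subsection{Absorbing a matching on a small set}

\begin{lem}\label{lem:unit}
Let $L_0,L_1,L_2$ be edge-disjoint small seeds, and let $J\subseteq G$ have maximum degree at most $\gamma^6n$. Let $S=X^+\cup Y^-\subseteq Z_a$, where $X$, $Y$ and $V(L_0\cup L_1\cup L_2)$ are pairwise disjoint and $1\le|X|=|Y|\le2\gamma^{10}n$. Then there is $A\subseteq G$, consisting of the three seeds and of internal edges outside $J$, such that
\begin{enumerate}
\item $A$ has degree $2$ on $S$ and degree $3$ elsewhere;
\item $A\cup M$ has a Hamilton decomposition for every perfect matching $M$ of $B[S]\sm A$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $X=\{x_1,\dots,x_m\}$ and $Y=\{y_1,\dots,y_m\}$. We use three colours $0,1,2$, one for each Hamilton cycle.

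A \emph{switch} has nine distinct vertices $v,v',w,w',u_0,u_1,u_2,z_1,z_2$ and ten edges of $B_a\sm J$: all edges from $\{v,v'\}$ to $\{u_0,u_1,u_2\}$ and all edges from $\{w,w'\}$ to $\{z_1,z_2\}$. It also has six connecting paths, drawn as $\leadsto$ below, three in each of the colours $1$ and $2$. Its edges can be coloured in two ways:
\[
\begin{array}{c|c|c}
\text{colour}&\text{initial state}&\text{flipped state}\\\hline
0&vu_0,\quad v'u_1&vu_1,\quad v'u_0\\
1&vu_1\leadsto wz_1\leadsto v'u_2\leadsto w'z_2&vu_2\leadsto w'z_1\leadsto v'u_1\leadsto wz_2\\
2&vu_2\leadsto wz_2\leadsto v'u_0\leadsto w'z_1&vu_0\leadsto w'z_2\leadsto v'u_2\leadsto wz_1
\end{array}
\]
Both states use each of the ten edges once, and the connecting paths keep their colours. In each of the colours $1$ and $2$, flipping replaces a path by another path with the same ends and the same vertex set. In colour $0$ it exchanges the heads of two edges. If those edges lie on different cycles of a $1$-factor, this merges the two cycles.

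We choose $m-1$ vertex-disjoint switches avoiding $X$, $Y$ and the seeds. We also choose, for each $h\in[m]$, a path of colour $0$ starting at $y_h$. It passes through the edge $v'u_1$ of switch $h-1$ (if $h>1$) and then through the edge $vu_0$ of switch $h$ (if $h<m$). All connecting paths are to have new interior vertices.

These choices can be made greedily, since only $O(\gamma^7n)$ vertices are ever used. The unused part of $B_a\sm J$ has $\Omega(n^2)$ edges, so it contains $K_{9,9}$ by the K\H{o}v\'ari--S\'os--Tur\'an theorem, and this supplies the ten edges of a switch. Once these edges are chosen for all switches, each required connection runs from a vertex whose copy in $V^-$ lies in $Z_a$ to one whose copy in $V^+$ lies in $Z_a$. So Lemma \ref{lem:connect} supplies it.

Put all switches in the initial state, and let $F_i$ be the linear forest of colour $i$. Add to $F_0$ the auxiliary pairs $x_hy_h$, which need not be edges of $G$. By Observation \ref{obs:seed}, each $L_i\cup F_i$ is a seed. Extend these seeds one at a time to Hamilton cycles $C_0,C_1,C_2$, avoiding $J$ and all edges already chosen. Lemma \ref{lem:extend} allows this: the available graph in each $Z_b$ arises from $B_b$ by deleting $O(\gamma^7n)$ vertices and a subgraph of maximum degree $O(\gamma^6n)$, so it is $(\gamma/4)$-good by Lemma \ref{lem:robust}(i). Let $P$ be $C_0$ without the auxiliary pairs, and set $A=P\cup C_1\cup C_2$. Property 1 is clear.

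Given $M$, the graph $P\cup M$ is a $1$-factor, and each of its cycles contains some $y_h$. For $h=1,\dots,m-1$ in turn, flip switch $h$ if its two edges of colour $0$ currently lie on different cycles. Colours $1$ and $2$ remain Hamilton cycles. In colour $0$ cycles are only merged, and after step $h$ the vertices $y_h$ and $y_{h+1}$ lie on the same cycle. So colour $0$ ends as a Hamilton cycle too.
\end{proof}

\subsection{Absorbing a perfect matching}

Set $s=\lceil\gamma^{-106}\rceil$, $t=\lceil\gamma^{-21}\rceil$ and $k=3st=O(\gamma^{-127})$.

\begin{lem}\label{lem:absorber}
Let $\mathcal L$ be a family of at least $r/2$ edge-disjoint small seeds, let $J\subseteq G$ have maximum degree at most $\gamma^{80}n$, and let $a\in[q]$. Then there is $A\subseteq G$, consisting of $k$ seeds of $\mathcal L$ and of internal edges outside $J$, such that
\begin{enumerate}
\item $A$ has degree $k-1$ on $Z_a$ and degree $k$ elsewhere;
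\item $A\cup M$ has a Hamilton decomposition for every perfect matching $M$ of $B_a\sm A$.
\end{enumerate}
\end{lem}

\begin{proof}
We find small sets $S_1,\dots,S_t$ and a reserve of edges which, together with any $M$, splits into $s$-regular graphs on these sets. K\"onig's theorem and Lemma \ref{lem:unit} then finish the proof.

\step1{Choosing the sets.}

Let $p=\gamma^{10}$. Choose disjoint subfamilies $\mathcal L_1,\dots,\mathcal L_t\subseteq\mathcal L$ of size $3s$ uniformly at random, and let $T_g=\bigcup_{L\in\mathcal L_g}V(L)^\pm$. Then $|T_g|\le12s\eps n$. Independently for each $g\in[t]$ and $v\in V$, select $v^+$ with probability $p$, select $v^-$ with probability $p$, and otherwise select neither. Let $U_g$ be the set of vertices of $Z_a$ selected for $g$.

A vertex outside $W$ lies on at most $2\eps n$ seeds of $\mathcal L$. So, conditioned on the choices for smaller indices, a given edge of $B_a$ lies inside $U_g\sm T_g$ with probability at least $p^2/2$. Note that $p^2t\ge\log^2n$. By Chernoff's inequality and Lemma \ref{lem:sample}, we can fix an outcome such that, for all distinct $g,g',g''$,
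\begin{itemize}
\item every edge of $B_a$ lies inside at least three of the sets $U_1\sm T_1,\dots,U_t\sm T_t$;
\item each side of $U_g$ has $p|Z_a|/2\pm n^{2/3}$ vertices, and $|U_g\cap U_{g'}\cap U_{g''}\cap V^+|\ge p^3r/2$;
\item $B[U_g]$ is a $\gamma^{15}n$-expander with degrees $pr\pm2\eps n$, and $B[U_g\cap U_{g'}]$ is a $\gamma^{25}n$-expander.
\end{itemize}
Delete $O(s\eps n)$ vertices from each $U_g\sm T_g$ to get a balanced set $S_g$, never deleting the same vertex for two indices. Every edge of $B_a$ still lies inside some $S_g$.

Below we choose edge-disjoint subgraphs of total maximum degree $O(st)\le\gamma^{80}n$. An edge is \emph{available} if it is not in $J$ and has not been chosen. By Lemma \ref{lem:robust}(i), at all times the available edges form a $(\gamma^{15}n/4)$-expander on $S_g$ with degrees $pr\pm O(\gamma^{80}n)$, and a $(\gamma^{25}n/4)$-expander on $S_g\cap S_{g'}$.

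\step2{Building $A$.}

For each pair $\{g,g'\}$, keep the available edges inside $S_g\cap S_{g'}$ with probability $\gamma^{-79}/n$. By Lemma \ref{lem:robust}(ii) we obtain a $\gamma^{-53}$-expander $R_{gg'}=R_{g'g}$ on $S_g\cap S_{g'}$ of maximum degree at most $2\gamma^{-79}$. By rounding, $R_{gg'}$ splits into two subgraphs whose degree functions $f_{gg'}$ and $f_{g'g}$ are within $1$ of half its degree function. We extend all functions by zero outside their domains.

Fix a perfect matching $M^0$ of $B_a$, which exists by Lemma \ref{lem:ham}. It serves only as a reference and is not added to $A$. Partition it into matchings $M_g^0$ lying inside $S_g$, and let $m_g^0$ be the degree function of $M_g^0$. On $S_g$ define
\[
f_g=s-m_g^0-\sum_{g'\ne g}f_{gg'}=s-O(\gamma^{-100}).
\]
This function is balanced. Apply Lemma \ref{lem:flow} to the available graph on $S_g$, with $\rho=s/(pr)$. We have $|f_g-\rho\deg|=O(\gamma^{-100}+\rho\gamma^{80}n)$, whereas $\rho\gamma^{15}n/4\ge\gamma^{-101}/4$. So there is a graph $R_g$ of available edges with degree function $f_g$.

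Finally, split each $\mathcal L_g$ into $s$ triples. Apply Lemma \ref{lem:unit} to each triple with $S=S_g$, avoiding $J$ and all edges chosen so far. Call the resulting graphs $A_{g1},\dots,A_{gs}$, and let $A$ be the union of all the graphs $R_{gg'}$, $R_g$ and $A_{gi}$. The graphs $R_{gg'}$ and $R_g$ have total degree $s|\{g:z\in S_g\}|-1$ at each $z\in Z_a$, which gives property 1.

\step3{Absorbing $M$.}

Partition $M$ into matchings $M_g$ lying inside $S_g$, with degree functions $m_g$. Put
\[
\psi_{gg'}=m_g^0m_{g'}-m_gm_{g'}^0.
\]
Then $\psi_{gg'}$ is supported on $S_g\cap S_{g'}$, and
\begin{equation}\label{eq:psi}
\psi_{gg'}=-\psi_{g'g},\qquad\sum_{g'}\psi_{gg'}=m_g^0-m_g.
\end{equation}
We adjust these functions to make them balanced. Let $\beta_{gg'}$ be the sum of $\psi_{gg'}$ over $V^+$ minus its sum over $V^-$. Initially $|\beta_{gg'}|\le2n$, and \eqref{eq:psi} implies $\sum_{g'}\beta_{gg'}=0$.

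For each $1<g<g'$, choose an integer function $\chi$ supported on $S_1\cap S_g\cap S_{g'}\cap V^+$, with sum $\beta_{gg'}$ and $|\chi|=O(\gamma^{-30})$. This is possible because that set has $\Omega(p^3n)$ elements. Subtract $\chi$ from $\psi_{gg'},\psi_{g'1},\psi_{1g}$ and add it to $\psi_{g'g},\psi_{1g'},\psi_{g1}$. This preserves \eqref{eq:psi} and the support condition. At the end $\beta_{gg'}=0$ for all $g,g'>1$, and hence also $\beta_{g1}=0$. Moreover $|\psi_{gg'}|=O(t\gamma^{-30})=O(\gamma^{-51})$.

By Lemma \ref{lem:flow} with $\rho=1/2$, each $R_{gg'}$ splits into a graph $R'_{gg'}$ with degree function $f_{gg'}+\psi_{gg'}$ and its complement $R'_{g'g}$, which has degree function $f_{g'g}+\psi_{g'g}$. By \eqref{eq:psi}, the graph $M_g\cup R_g\cup\bigcup_{g'\neq g}R'_{gg'}$ is $s$-regular on $S_g$. Split it into $s$ perfect matchings of $S_g$, and absorb them with $A_{g1},\dots,A_{gs}$. Doing so for every $g$ decomposes $A\cup M$ into Hamilton cycles.
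\end{proof}

\section{From seeds to Hamilton decompositions}\label{sec:count}

Both main theorems rest on the next lemma.

\begin{lem}\label{lem:main}
Assume $(*)$. If $G$ has a seed decomposition, then $\hd(G)\ge\big((1-\gamma)r/\E^2\big)^{rn}$.
\end{lem}

\begin{proof}
Set $d=2\lceil\gamma^{210}n\rceil$, $\mu=\gamma^{212}$ and $\theta=\mu^4$. Note that $\eps=o(\mu^{30})$.

\step1{Removing the absorbers.}

Apply Lemma \ref{lem:absorber} $d$ times for each $a\in[q]$, always with unused seeds of the decomposition and with $J$ the union of the earlier absorbers. This is possible because the total number of seeds used is $N=qdk=O(\gamma^{83}n)$. The union $A$ of the absorbers has degree $N-d$ outside $W^\pm$.

Let $L_1,\dots,L_{r'}$ be the remaining seeds, where $r'=r-N$. For $z\notin W^\pm$, let $\ell_i(z)\le\eps n$ be the number of $j>i$ such that $L_j$ covers $z$. The graph $G'$ of internal edges outside $A$ has degree $r'+d-\ell_0(z)$ at $z$.

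\step2{Splitting $G'$ into a regular part and a reserve.}

Put each edge of $G'$ into $Q$ with probability $\pi=d/(4n)$. By Lemma \ref{lem:robust} we may assume that each $Q[Z_a]$ is a $\mu n$-expander, and that each $(G'\sm Q)[Z_a]$ is a $(\gamma n/4)$-expander with degrees $x\pm2\eps n$. Here $x=(1-\pi)(r'+d)\ge r'+3d/4$. Apply Lemma \ref{lem:flow} in each $Z_a$ with $\rho=(r'+d/2)/x$, noting that $\min\{\rho,1-\rho\}\ge d/(4n)$. This gives an $(r'+d/2)$-regular digraph $D\subseteq G'\sm Q$ on $V\sm W$. Let $Q_0=G'\sm D\supseteq Q$.

Call a sequence $(M_1,\dots,M_{r'})$ of edge-disjoint $1$-factors of $D$ \emph{suitable} if each has at most $\sqrt n$ cycles. By Lemma \ref{lem:factors}, the number of suitable sequences is at least
\begin{equation}\label{eq:sequences}
\prod_{j=1}^{r'}\frac12\Big(\frac{j+d/2}{\E}\Big)^{n-|W|}\ge2^{-n}\Big(\frac{r'}{\E^2}\Big)^{r'(n-|W|)}.
\end{equation}

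\step3{Turning a suitable sequence into Hamilton cycles.}

We find Hamilton cycles $C_1,\dots,C_{r'}$ in turn, with
\[
L_i\subseteq C_i\subseteq L_i\cup M_i\cup Q_{i-1},\qquad|C_i\sm M_i|\le2\theta n,
\]
where $Q_i=(Q_{i-1}\cup M_i)\sm C_i$. These cycles are edge-disjoint. Since the unused edges of $M_i$ join the reserve, induction shows that $Q_i$ has degree exactly $d/2-\ell_i(z)$ at each $z\notin W^\pm$.

Suppose that $C_1,\dots,C_{i-1}$ have been found. They use at most $2\theta n^2$ edges of $Q$, so each $Q_{i-1}[Z_a]$ is a $(\mu n/4)$-expander by Lemma \ref{lem:robust}(i). Delete each edge of $M_i$ independently with probability $\theta$, and let $U\subseteq V^\pm$ be the set covered by the deleted edges. By Lemma \ref{lem:sample} we may assume that at most $3\theta n/2$ edges are deleted, that each $Q_{i-1}[U\cap Z_a]$ is a $4\mu^{10}n$-expander, and that each $z\notin W^\pm$ has $\theta d/2\pm2\eps n$ neighbours in $U$ in the graph $Q_{i-1}$.

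Choose a vertex outside $V(L_i)$ in each nonempty $V_{ab}$. Delete from $M_i$ all edges meeting these vertices or $V(L_i)$, and one edge from each remaining cycle. These are $O(\eps n)$ further edges. Let $F_i$ be what is left. By Observation \ref{obs:seed}, $L_i\cup F_i$ is a seed. Its set $U'$ of uncovered vertices satisfies $|U\triangle U'|=O(\eps n)$. Hence each $Q_{i-1}[U'\cap Z_a]$ has degrees $\theta d/2\pm O(\eps n)$, and is $\mu^{10}$-good by Lemma \ref{lem:robust}(i). Lemma \ref{lem:extend} now gives $C_i$, and $|C_i\sm M_i|\le n-|F_i|\le2\theta n$.

\step4{Completing and counting.}

The edges outside $A\cup C_1\cup\dots\cup C_{r'}$ are those of $Q_{r'}$ and of $D\sm\bigcup_iM_i$. They form a $d$-regular graph on each $Z_a$. Split this graph into $d$ perfect matchings, and absorb them with the $d$ absorbers for $a$. This produces a Hamilton decomposition of $G$ containing $C_1,\dots,C_{r'}$.

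The factor $M_i$ is determined by $C_i$ and the set $M_i\sm C_i$, which has at most $2\theta n$ edges. So each decomposition arises from at most $\big(r(n^2+1)^{2\theta n}\big)^{r'}$ suitable sequences. With \eqref{eq:sequences} this gives
\[
\log\hd(G)\ge rn\log(r/\E^2)-O(\gamma^{80}n^2\log n).
\]
Since $\gamma^{80}\log n=o(\gamma)$, the lemma follows.
\end{proof}

\section{Proof of Theorem \ref{thm:count}}

\begin{proof}[Proof of Theorem \ref{thm:count}]
The upper bound is \eqref{eq:upper}. For the lower bound, suppose that $G$ has a Hamilton decomposition, and take the $(2\gamma,\eps^3)$-frame of Lemma \ref{lem:frame}. There are at most $2\eps^3n^2$ special edges, so at most $2\eps^2n$ cycles of the decomposition contain more than $\eps n$ of them. Delete these cycles. We are left with an $r_1$-regular digraph $G_1$, where $r_1\ge r-2\eps^2n$, and the same sets form a $(\gamma,\eps)$-frame of $G_1$.

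Let $C$ be a remaining cycle and $L$ its set of special edges. Then $L$ is a linear forest covering $W^\pm$. The other edges of $C$ are internal, so $L$ leaves a balanced subset of each $Z_a$ uncovered, and following $C$ traverses all arcs of $\Gamma(L)$ in one closed walk. This walk visits every node, since $L$ is too small to cover any $Z_a$. So $L$ is a small seed, and $G_1$ has a seed decomposition. By Lemma \ref{lem:main}, with $c/2$ in place of $c$,
\[
\hd(G)\ge\hd(G_1)\ge\Big((1-\gamma)\frac{r_1}{\E^2}\Big)^{r_1n}\ge\Big((1-2\gamma)\frac r{\E^2}\Big)^{rn}.
\]
As $2\gamma\le n^{-\xi}$, this completes the proof.
\end{proof}

\section{Proof of Theorem \ref{thm:exist}}

Let $G$ be as in Theorem \ref{thm:exist}, and take the $(2\gamma,\eps^3)$-frame and the partition $Z_1^*,\dots,Z_q^*$ of Lemma \ref{lem:frame}. Since $c>1/4$, we have $q\le3$. The frame is also a $(\gamma,\eps)$-frame, so $(*)$ holds. Our task is to find a seed decomposition.

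The graph on $[q]$ which joins $a$ and $b$ when $V_{ab}\ne\emptyset$ is connected. Otherwise, as in the proof of Lemma \ref{lem:connect}, one of its components gives a set $S\subseteq V$ with $r/2\le|S|\le n/2$ that is left only by special edges. But $G$ is oriented, so at least $|S|(r-|S|/2)=\Omega(n^2)$ edges leave $S$. It follows that $\Gamma(L)$ is weakly connected for every linear forest $L$ that covers $W^\pm$ and has at most $\eps n$ edges.

\subsection{Splitting the crossing edges into pieces}

An edge $uv$ has \emph{type} $(a,b)$ if $u^+\in Z_a^*$ and $v^-\in Z_b^*$. It is \emph{crossing} if $a\ne b$. Regard an edge of type $(a,b)$ as an arc from $a$ to $b$ on the node set $[q]$, and let $D_a=|Z_a^*\cap V^+|-|Z_a^*\cap V^-|$. By regularity, the crossing edges have outdegree minus indegree equal to $rD_a$ at node $a$.

A \emph{piece} is a set of edges whose arcs form either a cycle (possibly a loop) or a path from a node with $D_a>0$ to a node with $D_b<0$. A piece has at most three edges and is a matching in $B$. By the usual decomposition of a flow into paths and cycles, the crossing edges can be partitioned into pieces.

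\begin{lem}\label{lem:pieces}
If $G$ has no locked triangle, then the crossing edges can be partitioned into pieces none of which contains a cycle of $G$.
\end{lem}

\begin{proof}
Since $G$ is oriented, a piece containing a cycle of $G$ is a triangle of $G$, and its arcs form a $3$-cycle. Take a partition with the fewest such pieces. Suppose that $T=\{e_1,e_2,e_3\}$ is one, where $e_i$ has type $(i,i+1)$. As $T$ is not locked, there is another crossing edge.

\smallskip
\textbf{Case 1:} Some other piece $P$ has an edge $f_1$ of the same type as an edge of $T$, say $e_1$. Exchange $e_1$ and $f_1$. The set $\{f_1,e_2,e_3\}$ is not a triangle, so by minimality $P-f_1+e_1$ is one. Thus $P=\{f_1,f_2,f_3\}$, with $f_i$ of the same type as $e_i$. Exchanging $e_2$ and $f_2$ instead shows that $\{f_1,e_2,f_3\}$ is a triangle as well. Write $e_1=uv$. The triangles $T$ and $\{e_1,f_2,f_3\}$ give $e_2\in\{vw,wu\}$ and $f_3\in\{vw',w'u\}$ for some $w\ne w'$. So $e_2$ and $f_3$ are not consecutive and cannot lie in a common triangle, a contradiction.

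\smallskip
\textbf{Case 2:} Every other crossing edge has a type of the form $(i+1,i)$. We may assume that a piece $P$ contains an edge $f$ of type $(2,1)$. The set $(P-f)\cup\{e_2,e_3\}$ has the same outdegree minus indegree as $P$ at each node, so it splits into pieces. It has no edge of type $(1,2)$ or $(2,1)$, so none of these pieces is a triangle. Replacing $T$ and $P$ by these pieces and $\{e_1,f\}$ contradicts minimality.
\end{proof}

\subsection{Assembling the pieces into seeds}

\begin{lem}\label{lem:assemble}
If the crossing edges can be partitioned into pieces containing no cycle of $G$, then $G$ has a seed decomposition.
\end{lem}

\begin{proof}
Make each non-crossing edge with both ends in $W$ a piece on its own. The special edges outside the pieces are then the non-crossing edges with exactly one end in $W$; call them \emph{home} edges. Each $z\in W^\pm$ is on at least $r/3-|W|$ home edges, and each $z\notin W^\pm$ is on at most $\eps^3n$ special edges.

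For $z\in W^\pm$ and $b\in[q]$, call the set of edges from $z$ to $Z_b$ a \emph{star}. A special edge is \emph{loose} if it lies in a star with at least $\eps^2n$ edges, and \emph{rigid} otherwise. Home edges are loose, and the rigid edges have maximum degree at most $4\eps^2n$. A type is \emph{rare} if it has fewer than $\eps n$ rigid edges, and its rigid edges are then also called rare. There are at most $9\eps n$ rare edges.

Write $r=r_1+\dots+r_K$ with $\log^2n\le r_g\le2\log^2n$. We split the special edges into acyclic groups $E_1,\dots,E_K$, and then split $E_g$ into $r_g$ seeds.

\step1{Distributing the pieces.}

Sort the path pieces into \emph{kinds} according to their pair of end nodes. Since $q\le3$, at most one $D_a$ is positive or at most one is negative. Hence there are at most two such kinds, and the number of pieces of each is divisible by $r$. The cycle pieces form one more kind, which we pad with fewer than $r$ empty pieces to make its size divisible by $r$.

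For a kind with $\lambda r$ pieces, give group $g$ exactly $\lambda r_g$ slots. Put the pieces that contain a rare edge into slots of distinct groups, which is possible as $9\eps n=o(K)$. Assign the other pieces of each kind to its remaining slots uniformly at random.

For any edge set $F$, the number of pieces in group $g$ meeting $F$ is at most $1$ plus a sum of at most three hypergeometric variables, of total mean at most $(1+o(1))|F|r_g/r$. By Chernoff's inequality we may therefore assume that, for all $g$,
\begin{enumerate}[(a)]
\item each $z\in W^\pm$ is on at most $0.7r_g$ edges of $E_g$;
\item if a type has $N$ rigid edges, then $O((1+N/n)\log^2n)$ of them lie in $E_g$.
\end{enumerate}
The choice of slots ensures that $|E_g|=O(\eps^3n\log^2n)$ and that
\begin{enumerate}[(a)]\setcounter{enumi}{2}
\item the arcs of $E_g$ have outdegree minus indegree equal to $r_gD_a$ at each node $a$.
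\end{enumerate}

\step2{Separating the rigid edges.}

Treat the non-rare types in increasing order of their number $N$ of rigid edges. Let $F$ be the set of rigid edges whose type is rare, already treated, or current. Call an edge of $F$ of the current type \emph{bad} if it shares a vertex of $G$ with another edge of $F$ in its group.

Given a bad $e\in E_g$, we seek a rigid edge $e'\in E_{g'}$ of the same type such that $e'$ meets no edge of $F\cap E_g$ and $e$ meets no edge of $F\cap E_{g'}$. By (b) and the degree bound for rigid edges, each requirement excludes $O(\eps^2(n+N)\log^2n)$ candidates. This is $o(N)$, because $N\ge\eps n$. So $e'$ exists, and exchanging the groups of $e$ and $e'$ reduces the number of bad edges. We repeat until there are none. These exchanges preserve (b), (c) and the group sizes.

At the end, two rigid edges of one group that share a vertex are both rare, and so they belong to the same piece. Hence the rigid edges of each group form a linear forest. Loose edges have not moved, so by (a) each $z\in W^\pm$ is on at most $0.7r_g+1\le r_g$ edges of $E_g$. Distribute the home edges at $z$ so that it is on exactly $r_g$ edges of each $E_g$. Property (c) and the bound $|E_g|=O(\eps^3n\log^2n)$ still hold.

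\step3{Separating the loose edges.}

The \emph{outer end} of a loose edge is its end in $V\sm W$. Call a loose edge \emph{bad} if its outer end lies on another edge of its group. Given a bad $e\in E_g$, we seek $e'\in E_{g'}$ in the same star such that the outer end of $e'$ is not in $V(E_g)$ and the outer end of $e$ is not in $V(E_{g'})$. The outer end of $e$ appears in at most $2\eps^3n$ groups, each containing at most $2\log^2n$ edges of the star. So only $O(\eps^3n\log^2n)<\eps^2n$ candidates are excluded. Exchanging $e$ and $e'$ reduces the number of bad edges, and preserves (c) and the degrees at $W^\pm$. We repeat until there are none.

No loose edge now lies on a cycle of its group. Thus each $E_g$ is acyclic, has degree $r_g$ on $W^\pm$, and has degree at most $1$ elsewhere.

\step4{Splitting the groups.}

By (c), the degrees of $E_g$ summed over $Z_a^*\cap V^+$ exceed those summed over $Z_a^*\cap V^-$ by $r_gD_a$. As $Z_a$ is balanced, the vertices of $W^\pm$ account for exactly this difference. So $E_g$ has equal degree sums on the two sides of $Z_a$, and we can add dummy edges inside the sets $Z_a$ to obtain an $r_g$-regular bipartite multigraph on $V^\pm$.

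Apply K\"onig's theorem and discard the dummy edges. This splits $E_g$ into $r_g$ matchings of $B$, each covering $W^\pm$ and leaving a balanced subset of every $Z_a$ uncovered. They are linear forests because $E_g$ is acyclic, and each has at most $\eps n$ edges. By the connectivity noted at the start of this section, they are small seeds.
\end{proof}

\subsection{Completing the proofs}

\begin{proof}[Proof of Theorem \ref{thm:exist}]
Clearly (i) implies (ii). Suppose that $G$ has a locked triangle. Counting edges gives $r|X_i|=e(X_i,Y_i)+1=r|Y_i|$, so $|X_i|=|Y_i|$. A $1$-factor has equally many edges with tail in $X_i$ and with head in $Y_i$, so it contains $e_i$ if and only if it contains $e_{i-1}$. Thus a $1$-factor through $e_1$ contains the whole triangle and is not a Hamilton cycle. Hence (ii) implies (iii). Finally, (iii) implies (i) by Lemmas \ref{lem:pieces}, \ref{lem:assemble} and \ref{lem:main}.
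\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:third}]
We first note that an $r'$-regular digraph with $r'>n/4+1$, whose double cover has at least three components, has no locked triangle. Indeed, deleting the edges of one would leave at least four components, each with at least $r'-1$ vertices on each side.

If $G$ has a locked triangle $T$, remove a $1$-factor containing an edge of $T$, and hence all of $T$. The double cover now has at least three components. By Theorem \ref{thm:exist} with a slightly smaller $c$, the remaining graph decomposes into $r-1$ Hamilton cycles. This proves the first assertion.

Now let $r\ge n/3$ and let $T$ be locked. Each $X_i$ and each $Y_i$ contains exactly one vertex of $T$ and at least $r-1$ vertices in all. A vertex of $X_i\sm V(T)$ has all its outneighbours in $Y_i$, so $|X_i|=|Y_i|\ge r$. Hence $n=3r$, and every pair in $X_i\times Y_i$ with at least one vertex outside $T$ is an edge.

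Let $n_{ij}=|(X_i\cap Y_j)\sm V(T)|$. As $G$ has no loops or $2$-cycles, $n_{ii}=0$ and $n_{ij}n_{ji}=0$. All row and column sums equal $r-1$, so $(n_{ij})$ is $r-1$ times a cyclic permutation matrix. Thus $G-V(T)$ is a copy of $\vec C_3(r-1)$. Outside $T$, each vertex of $T$ has one class as its outneighbourhood and a different class as its inneighbourhood, and each class occurs once in each role. So either all three vertices of $T$ follow the cyclic order of the classes or all three oppose it. Add each of them to the class it is not adjacent to. We see that $G$ is $\vec C_3(r)$ or one of the $\mathcal T_j(r)$, and the first is excluded by the opening remark.

Conversely, let $\vec C_3(r)$ have classes $A_1\to A_2\to A_3\to A_1$, and let $t_i\in A_i$ be the vertices of $T$. For $\mathcal T_1(r)$ take $X_i=A_i$ and $Y_i=A_{i+1}$. For $\mathcal T_2(r)$ and $\mathcal T_3(r)$ take $X_i=A_i-t_i+t_{i-1}$ and $Y_i=A_{i+1}-t_{i+1}+t_{i-1}$. After reversing the order of the indices if necessary, these partitions show that the triangle on $t_1,t_2,t_3$ is locked.
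\end{proof}

The three exceptional graphs are pairwise non-isomorphic for large $r$, since they have $3$, $6r-6$ and $6r-3$ edges against the majority orientation of their classes.

\section{Concluding remarks}

Our argument contains the theorem of K\"uhn and Osthus on robust outexpanders. Let $G$ be a regular robust $(\nu,\tau)$-outexpander with $r\ge cn$, for constants $0<\nu\le\tau<c$. Its frame has $q=1$, since otherwise $\{v:v^+\in Z_1\}$ would not expand. There are then no crossing edges and connectivity is automatic, so the proof of Lemma \ref{lem:assemble} applies even if $G$ has $2$-cycles. Lemma \ref{lem:main} gives $((1+o(1))r/\E^2)^{rn}$ Hamilton decompositions.

Theorem \ref{thm:exist} does not cover the window $(n-1)/4\le r\le(1/4+o(1))n$, in which a frame can have four parts and connectivity is no longer automatic. This window contains the regular bipartite tournaments. Granet \cite{Gra} proved that the large ones have Hamilton decompositions, so Theorem \ref{thm:count} counts these too. It would be interesting to list all exceptions with $n\le4r+1$.

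The exponent $\xi$ that we obtain is very small, and we do not know whether the lower bound can be brought within a factor $\exp(n\log^{O(1)}n)$ of \eqref{eq:upper}. Finally, let $\reg(G)$ be the largest degree of a regular spanning subgraph of $G$. Ferber, Long and Sudakov also conjectured that an oriented graph of minimum semidegree at least $cn$, with $c>3/8$, has $\reg(G)$ edge-disjoint Hamilton cycles. Corollary \ref{cor:third} confirms this when $\reg(G)>n/3$, but we have not proved it in general.

\end{document}
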